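\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\NN{\mathbb N}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\JJ{\mathbf J}

\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\TB}{TB}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\EH}{EH}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Open manifolds without tight structures]{On contact surgery and open manifolds without tight structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are contractible open $3$-manifolds on which every contact structure is overtwisted. For the manifolds obtained by tying knots into the stages of Whitehead's construction, we decide the existence of a positive tight structure by a series in the maximal Thurston--Bennequin numbers of these knots. We embed the compact stages into closed contact surgeries, much as Matkovi\v{c} does with knot complements, and there apply Menke's splitting of symplectic fillings.
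\end{abstract}

\maketitle

\section{Introduction}
The basic existence problem of three-dimensional contact topology asks which orientable manifolds carry a tight contact structure. Etnyre and Honda \cite{EH.n} showed that the Poincar\'e sphere has none for one of its orientations, so that its connected sum with its mirror has none at all. Lisca and Stipsicz \cite{LS} found all closed Seifert manifolds without a positive tight structure. As Li, Wan and Zhou record in \cite{LWZ}, no other source of examples has been found since. In particular, it has been open whether an irreducible manifold can lack tight structures for both orientations, and whether an aspherical manifold can lack them for even one.

We answer both questions for open manifolds; for closed manifolds they remain open. An irreducible orientable open manifold which is the interior of a compact one always has tight structures, by the work of Honda, Kazez and Mati\'c \cite{HKM.t} and of Tripp \cite{T}. Without the finiteness assumption this fails.

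\begin{thm}\label{thm:none}
There is a contractible, irreducible, open $3$-manifold on which every contact structure, positive or negative, is overtwisted, although each of its compact subsets embeds in $\RR^3$.
\end{thm}

The examples are increasing unions of solid tori. Let $V=S^1\times D^2$, with meridian $\mu$ and longitude $\lambda$. By a \emph{pattern} we always mean an oriented null-homologous knot $P\subset\Int V$, and we call it \emph{essential} if it does not lie in a ball. Let $\iota_P:V\to\Int V$ be an orientation-preserving embedding which takes the core to $P$ and $\lambda$ to the Seifert longitude of $P$. A sequence of patterns defines the oriented open manifold
\[W(P_1,P_2,\dots)=\varinjlim\big(V\xrightarrow{\ \iota_{P_1}\ }V\xrightarrow{\ \iota_{P_2}\ }V\longrightarrow\cdots\big).\]
We write $N_n$ for the $n^\text{th}$ copy of $V$ and $K_n$ for its core. The manifold is contractible because the inclusions $N_n\subset N_{n+1}$ are null-homotopic, and irreducible because every sphere lies in some $N_n$.

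Let $D_+$ and $D_-$ be the untwisted Whitehead patterns with positive and negative clasp. For a sequence $\JJ=(J_n)_{n\geq1}$ of oriented knots in $S^3$, set
\[W_\pm(\JJ)=W(D_\pm\#J_1,\ D_\pm\#J_2,\ \dots).\]
Manifolds of this kind go back to Bing, and to Kister and McMillan \cite{KM}. We denote the maximal Thurston--Bennequin number in the standard $3$-sphere by $\TB$.

\begin{thm}\label{thm:series}
The manifold $W_+(\JJ)$ carries a positive tight contact structure if and only if
\[\inf_{m\geq1}\ \sum_{n=1}^m 2^n\big(\TB(J_n)+2\big)>-\infty.\]
The same condition is necessary for $W_-(\JJ)$ to carry a positive tight structure.
\end{thm}

\begin{remark}\label{rmk:mirror}
Reversing the orientation of $W(P_1,P_2,\dots)$ replaces each pattern by its mirror. Hence, negative contact structures on $W_+(\JJ)$ are positive contact structures on $W_-(\overline{\JJ})$, where $\overline{\JJ}$ is the sequence of mirror knots.
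\end{remark}

\begin{example}
For a constant sequence $J_n=J$, the condition reads $\TB(J)\geq-2$. The unknot gives the Whitehead manifold, which is an open subset of $S^3$. The two trefoils have $\TB=1$ and $\TB=-6$, so the right-handed trefoil gives a contractible manifold with a positive tight structure and no negative one.
\end{example}

\begin{example}\label{ex:eight}
Let each $J_n$ be either the unknot or the figure-eight knot $E$. Both are amphichiral, with $\TB=-1$ and $\TB=-3$ respectively. When $J_m=E$, the $m^\text{th}$ partial sum equals
\[-2-\sum_{n<m,\ J_n=E}2^{n+1}.\]
So, if $E$ occurs infinitely often, however sparsely, then $W_+(\JJ)$ has no tight structure of either sign.
\end{example}

Among unions of solid tori, this behavior is in fact typical. Let $\mathcal P$ be the countable discrete set of isotopy classes of essential patterns, and give $\mathcal P^\NN$ the product topology.

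\begin{thm}\label{thm:generic}
The sequences for which $W(P_1,P_2,\dots)$ has no tight contact structure of either sign form a residual subset of $\mathcal P^\NN$. Moreover, any sequence in $\mathcal P^\NN$ can be turned into such a sequence by tying figure-eight knots into its terms.
\end{thm}

\begin{cor}\label{cor:many}
There is a continuum of pairwise non-homeomorphic contractible open $3$-manifolds without tight contact structures. Every connected, orientable, irreducible open $3$-manifold is homotopy equivalent to an orientable, irreducible open $3$-manifold without tight contact structures.
\end{cor}

\begin{proof}
For the first claim we use the method of McMillan \cite{McM}. For solid tori $A\subset\Int B$, let $i(A,B)$ be the least number of intersections of the core of $A$ with a meridian disk of $B$. By Schubert \cite{Sch}, this index is multiplicative for nested solid tori. In particular, it is not changed by tying local knots.

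Let $(N_n)$ and $(N'_n)$ be two exhaustions of one manifold, both given by essential patterns. For every $a$ and all sufficiently large $b<c$ there is $d$ with $N_a\subset N'_b\subset N'_c\subset N_d$, so $i(N'_b,N'_c)$ divides $i(N_a,N_d)\neq0$. Therefore, the set of primes which divide infinitely many $i(N_n,N_{n+1})$ is a topological invariant. A $p$-strand cable of $D_+$ has index $2p$, so every set of primes containing $2$ occurs. By Theorem \ref{thm:generic}, it also occurs for a manifold without tight structures.

For the second claim, let $M$ be the given manifold and $W$ the manifold of Theorem \ref{thm:none}. Remove from each the interior of a half-space neighborhood of a proper ray, and glue the two boundary planes. The result is homotopy equivalent to $M$, and it is irreducible by an innermost disk argument. The removed half-spaces are external collars, so it contains an open copy of $W$.
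\end{proof}

One step of our method has a parallel in the work of Matkovi\v{c} \cite{M} on the limit invariants of Legendrian knots. Each term of those limits is a contact manifold with convex torus boundary. She completes it to a closed contact surgery by a solid torus whose meridian is a Farey neighbor of the boundary slope, and carries information about the closed manifolds back to the limit. We treat the terms $N_m$ of our limit in the same way. Their completions are negative contact surgeries on the unknot, that is, Stein fillable lens spaces; for a single solid torus, such completions appear already in Honda's classification \cite{Ho.I}. We then show that the maximal Thurston--Bennequin number of the fixed knot $K_1$ in these lens spaces is not bounded below, which is absurd if they all come from one contact structure.

We have no control over which lens spaces occur, so we need an estimate that holds in all of them. Write $\TB_Y$ for the maximal Thurston--Bennequin number of a null-homologous knot type in a tight $(Y,\xi)$, and $P(K)$ for the untwisted satellite of $K$. Let $P[k]\subset S^3$ be the image of $P$ when $V$ is embedded as a neighborhood of the unknot with $\lambda$ going to the framing $k$.

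\begin{prop}\label{prop:satellite}
Let $K$ be a null-homologous knot in a Stein fillable lens space $(Y,\xi)$, and let $P$ be a pattern. If $\TB_Y(K)\leq-2$, then
\[\TB_Y(P(K))\leq\sup\big\{\TB(P[k])\ :\ k\geq-1-\TB_Y(K)\big\}.\]
For $P=D_\pm$ this holds also when $\TB_Y(K)=-1$.
\end{prop}

\begin{remark}
As in \cite{M}, the completions and the gluing maps of \cite{HKM.g} show that all the sutured classes $\EH(N_m)$ of a tight structure are non-zero. Thus, on our manifolds, tightness is equivalent to the non-vanishing of their direct limit. However, the Bennequin-type inequality in terms of $\tau_\xi$ cannot prove Theorem \ref{thm:none}, because $|\tau_\xi(K_1)|$ is bounded by the genus of $K_1$ in $N_2$. This is why we use the fillings of the closed surgeries.
\end{remark}

\begin{remark}
The difficulty in Proposition \ref{prop:satellite} lies in virtually overtwisted neighborhoods of $K$. McCullough \cite{McC}, building on examples of Yasui \cite{Y}, showed that these exist even in the standard $3$-sphere. We exclude them at slopes below $-1$ by Menke's theorem, which was applied to lens spaces by Etnyre and Roy \cite{ER} and by Christian and Li \cite{CL}.
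\end{remark}

\subsubsection*{Overview} Section \ref{Sec2} states the results we use on tight solid tori, symplectic fillings and Thurston--Bennequin numbers; familiarity with convex surfaces is assumed. Section \ref{Sec3} contains the proofs of Proposition \ref{prop:satellite}, Theorem \ref{thm:series}, Theorem \ref{thm:none} and Theorem \ref{thm:generic}, in this order.

\section{Preliminaries}\label{Sec2}
\subsection{Solid tori and contact surgery}\label{ss:tori}

\subsubsection*{Convention} Contact structures are positive unless stated otherwise, and coorientable; the latter is automatic on a contractible manifold. The curve $p\mu+q\lambda$ has slope $\frac pq$, and for a neighborhood of a null-homologous knot, $\lambda$ is the Seifert longitude. The \emph{slope} of a solid torus with convex boundary is the slope of its dividing curves. So, the standard neighborhood of a Legendrian knot has slope $\tb$, and a tight solid torus never has slope $\infty$. Two nested solid tori are \emph{concentric} if they differ by a thickened torus.

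\subsubsection*{Classification} We recall the results of Giroux \cite{Gi} and Honda \cite{Ho.I}. Let $N$ be a tight solid torus whose convex boundary has two dividing curves of slope $s$. Put $t=\lfloor s\rfloor$, and let
\[t=s_0<s_1<\dots<s_j=s\]
be the shortest increasing path from $t$ to $s$ in the Farey graph. Then $N$ consists of the standard neighborhood of a Legendrian core, of slope $t$, and of $j$ basic slices with boundary slopes $s_{i-1}$ and $s_i$. Each basic slice has a sign. Conversely, every choice of signs along a shortest path gives a tight solid torus.

We call $N$ \emph{mixed} if both signs occur. By \cite[Proposition 5.1]{Ho.I}, the torus $N$ is universally tight exactly when it is not mixed. In that case, its contact structure is determined by the boundary data, up to isotopy and coorientation.

\subsubsection*{Negative surgery} A contact surgery replaces the standard neighborhood of a Legendrian knot by a tight solid torus with a different meridian. Ding and Geiges \cite{DG} show that, when the coefficient is negative with respect to the contact framing, every such replacement is a Legendrian surgery along a link. In particular, negative contact surgeries in the standard $3$-sphere are Stein fillable.

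\subsection{Fillings of lens spaces}\label{ss:fillings}
Let $X$ be a Stein filling of a lens space $(Y,\xi)$. Since $Y$ is an $L$-space, we have $b_2^+(X)=0$ by Ozsv\'ath and Szab\'o \cite[Theorem 1.4]{OSz}.

A properly embedded oriented surface $F\subset X$ whose boundary is null-homologous in $Y$ can be closed up by a Seifert surface. The resulting class $\widehat F\in H_2(X)$ is well defined, as $H_2(Y)=0$. For two such surfaces with disjoint boundaries,
\begin{equation}\label{eq:link}
F\cdot F'=\lk_Y(\partial F,\partial F')+\widehat F\cdot\widehat{F'}.
\end{equation}
If $F$ is a smooth disk with $\widehat F=0$ and with Legendrian boundary $L$, then the slice-Bennequin inequality for fillings \cite{AM,LM,MR} gives
\begin{equation}\label{eq:slice}
\tb(L)\leq-1.
\end{equation}

A \emph{mixed torus} in a tight contact manifold is a convex torus which is the common boundary of two basic slices of opposite signs. The following result is due to Menke; see \cite[Theorem 1.1]{CM}, and the accounts in \cite{ER,CL}.

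\begin{thm}\label{thm:menke}
Let $X$ be an exact filling of a closed contact $3$-manifold $(Y,\xi)$, and let $T\subset Y$ be a mixed torus. Then there is a slope $e$ on $T$, joined in the Farey graph to the dividing slope of $T$, with the following property. Let $Y'$ be obtained by cutting $Y$ along $T$ and gluing in two solid tori of meridional slope $e$. Then $X$ is recovered from an exact filling of $Y'$ by attaching a round symplectic $1$-handle along these two solid tori.
\end{thm}

The round handle is $S^1\times D^2\times[0,1]$, attached along $S^1\times D^2\times\{0,1\}$. We only use its middle level: \emph{the torus $T$ bounds a properly embedded solid torus in $X$ whose meridian has slope $e$.}

\subsection{Thurston--Bennequin numbers}

\subsubsection*{Genus and connected sum} Let $K$ bound a Seifert surface of genus $g$ in a tight $(Y,\xi)$, and let $J$ be a knot in $S^3$. By Eliashberg \cite{El}, and by Etnyre and Honda \cite{EH.s}, respectively,
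\begin{equation}\label{eq:genus}
\TB_Y(K)\leq 2g-1,
\end{equation}
\begin{equation}\label{eq:sum}
\TB_Y(K\#J)=\TB_Y(K)+\TB(J)+1.
\end{equation}
In particular, each figure-eight summand lowers $\TB_Y$ by $2$.

\subsubsection*{Patterns} A pattern has a Seifert surface inside $V$. So, if it is Legendrian for some contact structure on $V$, its Thurston--Bennequin number is defined there and is preserved by every contact embedding of $V$.

The pattern $D_\pm$ bounds a surface of genus one, the plumbing of a positive or negative Hopf band with an annulus bounded by two copies of $\lambda$. Hence, $D_\pm$ is a band sum of two oppositely oriented copies of $\lambda$. The knots $D_\pm[k]$ are twist knots: $D_\pm[0]$ is the unknot, $D_+[-1]$ the right-handed trefoil, $D_+[1]$ the figure-eight knot, and $D_-[1]$ the left-handed trefoil. For $k\geq1$ we have $\TB(D_+[k])=-2k-1$ and $\TB(D_-[k])=-2k-4$; see \cite[Theorem 1.1]{ENV}. Thus,
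\begin{equation}\label{eq:twist}
\TB(D_\pm[k])\leq-2k-1\quad\text{for all }k\geq0.
\end{equation}

\subsubsection*{Arc index} The last two facts are needed only for Theorem \ref{thm:generic}. Dynnikov and Prasolov \cite{DP} prove that the arc index of a knot $J\subset S^3$ satisfies
\begin{equation}\label{eq:arc}
\alpha(J)=-\TB(J)-\TB(\overline J).
\end{equation}
Kouno, Motegi and Shibuya \cite{KMS} prove that, if $P$ meets every meridian disk of $V$ at least twice, then each knot type occurs only finitely many times among the $P[k]$. This applies to every essential pattern.

\section{Proofs}\label{Sec3}

A convex torus around a given Legendrian knot may have many dividing curves. We deal with this first, by Honda's method of attaching templates \cite{Ho.f}.

\begin{lem}\label{lem:two}
Let $N$ be a tight solid torus with convex boundary, of slope $s$. Then $N$ contains a concentric solid torus $N'$ whose convex boundary has two dividing curves of slope $s$, and $N$ admits a contact embedding into $N'$ which has concentric image and preserves $\mu$ and $\lambda$.
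\end{lem}

\begin{proof}
If $\partial N$ has more than two dividing curves, a boundary-parallel dividing arc on a convex meridian disk gives a bypass which lowers their number by two and keeps the slope. Repeating this, we reach $N'$.

The layer $B=N\setminus\Int N'$ is non-rotative. Otherwise, its two boundary slopes being equal, it would contain convex tori of all slopes, including $\infty$. By \cite[Section 5]{Ho.I} and \cite{Ho.f}, we can identify $B$ with the $S^1$-invariant structure on $A\times S^1$ determined by a dividing set $\Gamma$ on the annulus $A$, where the $S^1$-direction has slope $s$. The set $\Gamma$ consists of two arcs crossing $A$, and of arcs with both ends on the outer boundary.

If there is an arc of the second kind, choose one whose ends $x,y$ are consecutive among the ends on the outer boundary, and let $z$ be the next end after $y$. Add an outer collar to $A$, in which $y$ is joined to $z$ and all the other ends are continued straight across. As $y$ and $z$ belong to different arcs, no closed curve appears, and the number of arcs drops by one. By induction, we get an annulus $A^+\supset A$ with a dividing set that extends $\Gamma$ and consists of just two crossing arcs.

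The corresponding structure on $A^+\times S^1$ is an invariant collar of $\partial N'$, and it contains $B$. So, $N$ lies in the union of $N'$ and an invariant collar, and the flow of a transverse contact vector field shrinks this union into $N'$.
\end{proof}

\begin{lem}\label{lem:cap}
Let $N$ and $N'$ be as in Lemma \ref{lem:two}, and put $t=\lfloor s\rfloor$.
\begin{enumerate}
\item There is a contact embedding of $N$ into a Stein fillable lens space.
\item If $N'$ is not mixed, there is a contact embedding of $N$ into the standard $3$-sphere as a neighborhood of the unknot, with $\lambda$ going to the framing $-1-t$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:two}, it is enough to embed $N'$. We replace $\lambda$ by $\lambda_0=\lambda+(t+1)\mu$. This lowers all slopes by $t+1$, so the path of Subsection \ref{ss:tori} becomes
\[-1=s_0<s_1<\dots<s_j<0.\]

(1) The innermost solid torus, of slope $-1$, is the complement of the standard neighborhood of the Legendrian unknot $U\subset S^3$ with $\tb(U)=-1$. Here $\lambda_0$ is the meridian of $U$, and $\mu$ is its Seifert longitude.

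Choose a Farey neighbor $r\in(s_j,0)$ of $s_j$ whose denominator is larger than that of $s_j$. Then $s_j$ is the left Farey parent of $r$, so every increasing path from $-1$ to $r$ passes through $s_j$. Hence, $s_0,\dots,s_j,r$ is the shortest such path. Glue to $N'$ the tight solid torus with boundary slope $s_j$ and meridional slope $r$. By the classification, its union with the $j$ basic slices of $N'$ is a tight solid torus, whatever their signs are.

The closed manifold is therefore a contact surgery on $U$. Its smooth coefficient is $\frac1r<-1$, and its contact coefficient is $1+\frac1r<0$. So, it is a Stein fillable lens space.

(2) The complement of a transverse Hopf fiber in the standard $3$-sphere is a universally tight open solid torus. Away from its core, it is foliated by pre-Lagrangian tori whose slopes run through $(-\infty,0)$. Perturb the torus of slope $s_j$ to be convex with two dividing curves. It bounds a universally tight unknotted solid torus. The classification identifies this solid torus with $N'$, possibly reversing the coorientation, so that $\lambda_0$ is the Seifert longitude. Then $\lambda=\lambda_0-(t+1)\mu$ is the framing $-1-t$.
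\end{proof}

\begin{lem}\label{lem:mixed}
Let $X$ be a Stein filling of a lens space $(Y,\xi)$, and let $K\subset Y$ be a null-homologous knot. Suppose that $K$ is the core of a mixed solid torus $N'$ of slope $s<0$. Then $\lfloor s\rfloor=-1$ and $\TB_Y(D_\pm(K))\leq-1$.
\end{lem}

\begin{proof}
Put $t=\lfloor s\rfloor\leq-1$. Two consecutive basic slices of $N'$ have opposite signs, and the torus $T$ between them is a mixed torus. Its slope lies strictly between $t$ and $t+1$. By Theorem \ref{thm:menke}, $T$ bounds a properly embedded solid torus in $X$ whose meridional slope $e$ is a Farey neighbor of the slope of $T$. No Farey edge crosses the edge from $t$ to $t+1$, so
\[t\leq e\leq t+1\leq0.\]

Write $e=\frac pq$ in lowest terms, with $q>0$. Let $\Delta$ and $\Delta'$ be two disjoint, coherently oriented meridian disks of this solid torus. They are properly embedded in $X$, and their boundaries $\gamma$ and $\gamma'$ are parallel curves on $T$ of class $p\mu+q\lambda$. As $K$ is null-homologous, so are $\gamma$ and $\gamma'$, and $\lk_Y(\gamma,\gamma')=pq$. The chain $\Delta-\Delta'$ is homologous to an annulus in $T$, and $H_2(Y)=0$, so $\widehat\Delta=\widehat{\Delta'}$. Now \eqref{eq:link} reads
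\[\widehat\Delta\cdot\widehat\Delta=-pq.\]
Since $b_2^+(X)=0$, we get $p\geq0$. Therefore $e=0$ and $t=-1$.

In particular, $\gamma$ and $\gamma'$ are parallel Seifert longitudes of $K$, and $D_\pm(K)$ is a band sum of $\gamma$ and $-\gamma'$. Joining $\Delta$ and $-\Delta'$ by this band, we obtain a smooth disk $F\subset X$ with boundary $D_\pm(K)$ and with $\widehat F=\widehat\Delta-\widehat{\Delta'}=0$. By isotopy extension, every Legendrian representative of $D_\pm(K)$ bounds such a disk, and \eqref{eq:slice} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:satellite}]
Assume $\TB_Y(K)\leq-1$, and let $L$ be a Legendrian representative of $P(K)$. Then $L$ lies as the pattern $P$ in a solid torus $N$ whose core is isotopic to $K$. After a small perturbation, $\partial N$ is convex, of some slope $s$. Let $N'\subset N$ be as in Lemma \ref{lem:two}. It contains a Legendrian core with $\tb=t=\lfloor s\rfloor$. Hence $t\leq\TB_Y(K)\leq-1$, and $s<0$.

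If $N'$ is not mixed, Lemma \ref{lem:cap}(2) takes $L$ to a Legendrian representative of $P[-1-t]$ in the standard $3$-sphere, with the same Thurston--Bennequin number. So,
\[\tb(L)\leq\TB(P[k])\quad\text{for }k=-1-t\geq-1-\TB_Y(K).\]

If $N'$ is mixed, Lemma \ref{lem:mixed} gives $t=-1$, and so $\TB_Y(K)=-1$. In this case the proposition concerns only $P=D_\pm$, and the same lemma gives $\tb(L)\leq-1=\TB(D_\pm[0])$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:series}]
Put $a_n=\TB(J_n)+2$. First, observe that every null-homologous knot $K$ in a Stein fillable lens space $Y$ satisfies
\begin{equation}\label{eq:double}
\TB_Y(D_\pm(K))\leq2\TB_Y(K)+1.
\end{equation}
For $\TB_Y(K)\geq0$ this follows from \eqref{eq:genus}, and for $\TB_Y(K)\leq-1$ from Proposition \ref{prop:satellite} and \eqref{eq:twist}.

\emph{Necessity.} Let $\xi$ be a positive tight structure on $W_\pm(\JJ)$, and fix a Legendrian representative $L\subset\Int N_1$ of $K_1$. Given $m\geq1$, perturb $\partial N_{m+1}$ to be convex, and embed $N_{m+1}$ into a Stein fillable lens space $Y$ by Lemma \ref{lem:cap}(1). For $n\leq m$, the knot $K_n$ has a Seifert surface in $N_{n+1}$. So, it is null-homologous in $Y$, and its Seifert longitude there is the longitude $\lambda$ of $N_n$. Set $u_n=\TB_Y(K_n)$.

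The knot $K_m$ is the connected sum of $J_m$ and a knot which bounds a surface of genus one. By \eqref{eq:genus} and \eqref{eq:sum}, we have $u_m\leq a_m$. For $n<m$ we have $K_n=D_\pm(K_{n+1})\#J_n$, and \eqref{eq:sum} and \eqref{eq:double} give
\[u_n\leq a_n+2u_{n+1}.\]
Consequently,
\[\tb(L)\leq u_1\leq\sum_{n=1}^m2^{n-1}a_n.\]
The number $\tb(L)$ is computed in $N_2$, so it does not depend on $m$. Hence, the partial sums are bounded below.

\emph{Sufficiency.} If the partial sums are bounded below, then
\[t_n=\inf_{m\geq n}\ \sum_{i=n}^m2^{i-n}a_i\]
is an integer for every $n$, and
\[t_n=a_n+2\min(0,t_{n+1}).\]
Let $\zeta_n$ be the tight structure which makes $V$ the standard neighborhood of a Legendrian core with contact framing $\lambda+t_n\mu$. We construct a contact embedding $(V,\zeta_n)\to(\Int V,\zeta_{n+1})$ isotopic to $\iota_{D_+\#J_n}$.

Put $t=\min(0,t_{n+1})$. Stabilize the core of $(V,\zeta_{n+1})$ until its contact framing is $\lambda+t\mu$, and identify its neighborhood with a neighborhood of the zero section in $J^1(S^1)$. There, take the Legendrian Whitehead pattern (see \cite{NT}). Its front has two oppositely oriented horizontal strands, closed by a clasp with two cusps and two positive crossings, so it has $\tb=1$.

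Insert $-2t$ further crossings between the two horizontal strands, without adding cusps. These form $-t$ right-handed full twists, which change the framing of the double from $\lambda+t\mu$ to $\lambda$. The new crossings are negative, because the strands are oppositely oriented. We have thus represented $D_+$ with $\tb=1+2t$. The connected sum with a representative of $J_n$ of maximal Thurston--Bennequin number is a Legendrian representative $\Lambda_n$ of $D_+\#J_n$ with
\[\tb(\Lambda_n)=1+2t+\TB(J_n)+1=t_n.\]

Now map $(V,\zeta_n)$ onto a standard neighborhood of $\Lambda_n$, respecting the orientations of the cores. This map preserves contact framings, so it takes $\lambda$ to the Seifert longitude of $\Lambda_n$, as required. By isotopy extension, the direct limit of these embeddings is diffeomorphic to $W_+(\JJ)$ as an oriented manifold. Its contact structure is tight, since an overtwisted disk would lie in one of the $(V,\zeta_n)$.
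\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:none}]
Take $W=W_+(\JJ)$ with $J_n=E$ for all $n$. It is contractible and irreducible, and each of its compact subsets lies in a solid torus. Since $\TB(E)+2=-1$, Theorem \ref{thm:series} excludes positive tight structures. Since $E$ is amphichiral, the same theorem and Remark \ref{rmk:mirror} exclude negative ones.
\end{proof}

For general patterns, the following takes the place of \eqref{eq:twist}.

\begin{lem}\label{lem:twist}
If $P$ is an essential pattern, then $\TB(P[k])\to-\infty$ as $k\to+\infty$.
\end{lem}

\begin{proof}
View $V$ as the standard neighborhood of a Legendrian core with contact framing $\lambda$, and fix in it a Legendrian representative $\Lambda$ of the mirror pattern $\overline P$. For $k\geq1$, identify $V$ with the standard neighborhood of a Legendrian unknot with $\tb=-k$. Then $\Lambda$ becomes a representative of $\overline P[-k]$, which is the mirror of $P[k]$. By \eqref{eq:arc},
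\[\TB(P[k])\leq-\alpha(P[k])-\tb(\Lambda).\]
Only finitely many knot types have arc index below a given bound, and each of them occurs finitely many times among the $P[k]$. So, $\alpha(P[k])\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $P$ be an essential pattern and $C$ a number. By Proposition \ref{prop:satellite} and Lemma \ref{lem:twist}, there is $C'$ such that
\begin{equation}\label{eq:pass}
\TB_Y(K)\leq-C'\quad\Longrightarrow\quad\TB_Y(P(K))\leq-C\ \text{ and }\ \TB_Y(\overline P(K))\leq-C
\end{equation}
for all null-homologous knots $K$ in all Stein fillable lens spaces $Y$.

Suppose we are given essential patterns $P_1,\dots,P_{n-1}$ and $Q$. Put $C_1=n$, and for $i<n$ let $C_{i+1}$ be a constant $C'$ in \eqref{eq:pass} for $P=P_i$ and $C=C_i$. Let $g$ be the genus of a Seifert surface of $Q$ in $V$, and fix $l=l(P_1,\dots,P_{n-1},Q)\in\NN$ with
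\[2g-1-2l\leq-C_n.\]
We say that a sequence in $\mathcal P^\NN$ \emph{drops at $n$} if, for some essential $Q$, its term $P_n$ is the connected sum of $Q$ with $l(P_1,\dots,P_{n-1},Q)$ copies of $E$.

Let $\xi$ be a tight structure of either sign on $W(P_1,P_2,\dots)$. Orient the manifold by $\xi$; this either keeps all the patterns or mirrors all of them. Fix a Legendrian representative $L\subset\Int N_1$ of $K_1$. If the sequence drops at $n$, embed $N_{n+1}$ into a Stein fillable lens space $Y$ by Lemma \ref{lem:cap}(1). By \eqref{eq:genus}, \eqref{eq:sum} and the amphichirality of $E$, we have $\TB_Y(K_n)\leq-C_n$. Repeated use of \eqref{eq:pass} gives
\[\tb(L)\leq\TB_Y(K_1)\leq-n.\]
Therefore, a sequence which drops at infinitely many $n$ defines a manifold with no tight structure of either sign.

Whether a sequence drops at $n$ depends only on its first $n$ terms, and any $n-1$ terms can be continued so that it does. So, for each $m$, the sequences which drop at some $n\geq m$ form an open dense set. The intersection of these sets is residual, which proves the first claim.

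Finally, given $(Q_n)\in\mathcal P^\NN$, define $P_n$ inductively as the connected sum of $Q_n$ with $l(P_1,\dots,P_{n-1},Q_n)$ copies of $E$. This sequence drops at every $n$.
\end{proof}

\end{document}
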